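\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}_m}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\bk}{\mathbf k}
\newcommand{\one}{\mathbf 1}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title[Scalar Curvature Rigidity via Time-Dependent Metrics]{Scalar Curvature Rigidity of Compact Lie Groups and Symmetric Spaces via Time-Dependent Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F:(M,g)\to(N,g_N)$ be a map of non-zero degree between closed oriented manifolds of the same dimension, where $N$ has non-negative sectional curvature and $\Ric_N=\kappa g_N$. We prove that the lowest eigenvalue of $-4\Delta+R_g-\kappa|dF|^2$ is at most zero, and determine the case of equality. It follows that these Einstein manifolds, all compact symmetric spaces and all compact normal homogeneous spaces are length extremal in the sense of Gromov, and rigid when their Ricci curvature is positive. In particular, this answers Gromov's question on bi-invariant metrics of compact Lie groups. No spin condition and no restriction on the dimension or the Euler characteristic is needed. The main tool is a discrete harmonic map heat flow along an increasing family of metrics, which turns any violation of the sharp inequality into maps with arbitrarily small Lipschitz constant.
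\end{abstract}

\maketitle

\textit{Key words: time-dependent metric, diffusion operator, scalar curvature, rigidity, symmetric space, harmonic map heat flow, $\mu$-bubble}

\bigskip

\textit{MSC 2020: 53C21, 53C24, 53C35, 58J35.}

\section{Introduction}

This article uses diffusion along a varying metric to compare scalar curvatures. Let $F:(M,g)\to(N,g_N)$ be a smooth map between closed Riemannian manifolds, and let $R_g$, $R_N$ be their scalar curvatures. For $W\in C^\infty(M)$ write
\[
\lambda(g,W):=\text{the lowest eigenvalue of }-4\Delta_g+R_g-W .
\]
The target will enter only through the constant
\begin{equation}\label{kappa}
\kappa(N):=\sup\Big\{\sum_{i\ne j}K_N(v_i,v_j)\,a_ia_j:\ a_i\ge0,\ \sum_i a_i^2=1\Big\}\ \ge0,
\end{equation}
where $K_N$ is the sectional curvature and $(v_i)$ runs over the orthonormal bases of all tangent spaces of $N$. If $N$ is Einstein and $K_N\ge0$, then $\kappa(N)$ is the Einstein constant. Our main result (Theorem \ref{main}) is that, in the oriented and equidimensional case,
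\begin{equation}\label{intro}
\deg F\neq0\quad\Longrightarrow\quad \lambda\big(g,\kappa(N)|dF|^2\big)\le0 .
\end{equation}

Following Gromov \cite{G18,G23}, a metric $g_N$ is called \emph{length extremal} if $g\ge g_N$ and $R_g\ge R_N$ together imply $R_g=R_N$. It is called \emph{length rigid} if they imply $g=g_N$. Llarull \cite{Ll} proved rigidity of the round sphere, Min-Oo \cite{MO} treated Hermitian symmetric spaces, and Kramer \cite{Kr} obtained further examples from totally geodesic fibrations. Goette and Semmelmann \cite{GS} covered manifolds with non-negative curvature operator and non-zero Euler characteristic, as well as symmetric spaces $G/K$ of compact type with $\operatorname{rk}G-\operatorname{rk}K\le1$. See \cite{Li} for scale-invariant versions and \cite{BG} for dimension four. These proofs use a twisted Dirac operator. They need a non-vanishing index and, for maps from other manifolds, a spin condition. The spin condition has recently been removed for the sphere by Wang, Wang, Xie and Zhu \cite{WWXZ}.

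The index in question gives no information for simple Lie groups of rank at least two, or for spaces such as $SU(5)/SO(5)$ and $E_6/F_4$. Gromov asked whether compact symmetric spaces are always extremal, and in particular whether bi-invariant metrics are \cite{G18,G23}. Sun and Dai \cite{SD} proved the latter among left-invariant competitors. To our knowledge the question has remained open for general competitors, already on $SU(3)$. We deduce from \eqref{intro} an affirmative answer for all compact symmetric spaces, all Einstein manifolds of non-negative sectional curvature and all compact normal homogeneous spaces (Theorem \ref{rigid}).

Our starting point is the theory of diffusion operators $L_t=\Delta_t+Z_t$ on manifolds with time-dependent metrics. Cheng \cite{Ch} showed that gradient estimates for the associated semigroup are equivalent to lower bounds on $\Ric_t-\nabla^tZ_t-\frac12\partial_tg_t$. Thus a motion of the metric can make up for missing Ricci curvature. We ask what can be achieved when only the \emph{scalar} curvature is controlled, but the motion of the metric is ours to choose. The answer (Theorem \ref{deform}) is a gradient decay statement with a sharp threshold. If $\alpha>\kappa(N)$ and $\lambda(g,\alpha|dF|^2)>0$, then by enlarging $g$ and diffusing $F$ we can make the Lipschitz constant arbitrarily small while $\lambda(g,0)$ stays bounded away from zero. Any obstruction to such maps, however far from sharp, then yields the sharp inequality.

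Several ingredients come from earlier work. The weighted scalar curvature and the device of fixing a measure are Perelman's \cite{Pe}. The quantity $R-\alpha|dF|^2$ appears in M\"uller's coupling of the Ricci flow with the harmonic map heat flow \cite{Mu}. Lee and Tam \cite{LT} used these two flows to study the rigidity of Lipschitz maps. Deforming a metric to the graph of a solution of a prescribed mean curvature equation goes back to Schoen and Yau \cite{SY81}. Such deformations, applied to one coordinate of a Euclidean-valued map at a time, occur in recent work on topological obstructions; see \cite{HA}, and \cite{OAI} for the wider context. What is new here is a deformation which follows a curved target and loses nothing up to the sharp constant.

In Section 2 we record how the weighted scalar curvature behaves on hypersurfaces and under two kinds of changes of the metric.

In Section 3 we prove the deformation theorem. The continuous flow behind it is not known to exist for all time, so we replace it by discrete steps. Each step solves only scalar equations, and its estimates do not depend on the curvature of $g$.

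In Section 4 we prove a non-sharp obstruction by dimension descent, and combine it with the deformation theorem to obtain \eqref{intro} and the rigidity results. Obstructions of this type are known in all dimensions \cite{BZ}, building on \cite{SY79,LUY,BW}. We give a full proof because we need a version with Perelman's weight.

Throughout, closed manifolds are connected and maps are smooth. For a linear map, $|\cdot|$, $\|\cdot\|$ and $|\cdot|_1$ denote the Hilbert--Schmidt, operator and trace norms. The Riemannian measure of $g$ is $\mu_g$.

\section{Preliminaries}

Let $m=e^{-f}\mu_g$ be a smooth positive measure on an $n$-manifold $(M,g)$. The divergence $\dv X=\operatorname{div}X-Xf$ depends only on $m$. Put
\[
L=\dv\nabla,\qquad \Ric_f=\Ric+\nabla^2f,\qquad R_f=R(g,m)=R_g+2\Delta f-|\nabla f|^2 .
\]
For $w>0$ one has
\begin{equation}\label{weight}
R_{f-2\log w}=R_f-4Lw/w .
\end{equation}
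When $M$ is closed, let $\cF(g,m)=\int R_f\,dm=\int\tr_g\Ric_f\,dm$. By \eqref{weight},
\begin{equation}\label{form}
\cF(g,w^2m)=\int\big(4|\nabla w|^2+R_fw^2\big)\,dm .
\end{equation}
Hence $\lambda(g,W)$ is the infimum of $\cF(g,m)-\int W\,dm$ over smooth positive probability measures $m$. The minimizing measure satisfies $R_f-W=\lambda(g,W)$ pointwise. We shall also use the integrated Bochner formula for vector fields,
\begin{equation}\label{boch}
\int\Ric_f(X,X')\,dm=\int\big(\dv X\,\dv X'-\tr(\nabla X\circ\nabla X')\big)\,dm .
\end{equation}

\begin{proposition}\label{formulas}
\begin{itemize}
\item[(i)] Let $\Sigma$ be a hypersurface with unit normal $\nu$, second fundamental form $S$ and weighted mean curvature $H_f=\tr S-\nu f$. Move $\Sigma$ with normal speed $\ell>0$, and let $\ell\dot H_f$ be the derivative of $H_f$. Then
\begin{align}
\dot H_f&=-\ell^{-1}L^\Sigma\ell-|S|^2-\Ric_f(\nu,\nu),\label{jac}\\
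R^\Sigma_{f-\log\ell}&=R_f+2\dot H_f+H_f^2+|S|^2+|\nabla^\Sigma\log\ell|^2 .\label{gauss}
\end{align}
\item[(ii)] For $t\in C^\infty(M)$ put $\hat g=g+dt\otimes dt$, $\Theta=(1+|dt|^2)^{-1/2}$, $X=\Theta\nabla t$ and $D=\dv X$. Then $\hat g^{-1}=g^{-1}-X\otimes X$ and
\[
R(\hat g,m)\ge R(g,m)+2\,dD(X)+D^2+\Theta^4|\nabla^2t|^2 .
\]
\item[(iii)] Let $M$ be closed and $g'^{-1}=g^{-1}+\bk$, where $\bk$ is symmetric and $|\bk|\le1/2$. Then
\[
\cF(g',m)\ge\cF(g,m)+\int\big(\langle\Ric_f,\bk\rangle-C_n|\nabla\bk|^2\big)\,dm .
\]
\end{itemize}
\end{proposition}

\begin{proof}
(a). Formula \eqref{jac} is the usual variation of the mean curvature. The Gauss equation gives $R_f=R_f^\Sigma+2\Ric_f(\nu,\nu)+|S|^2-H_f^2$. Together with \eqref{weight} on $\Sigma$ and \eqref{jac}, this gives \eqref{gauss}.

(b). Let $p=|dt|$ and $a=\Theta p$, so that $a^2+\Theta^2=1$. By continuity it suffices to work on $\{p>0\}$, since the assertion is trivial in the interior of $\{p=0\}$. Apply \eqref{gauss} to the level sets of $t$, for both metrics. A dot denotes the derivative along $\nu=\nabla t/p$. The two speeds are $1/p$ and $1/a$. The induced metrics and the functions $f-\log\ell$ are the same in both cases, because $m$ is fixed. For $\hat g$ the normal is $\Theta\nu$, the second fundamental form is $\Theta S$, and the weighted mean curvature is $\hat H=\Theta H_f+\dot\Theta$. Also $D=aH_f+\dot a$. From $a^2+\Theta^2=1$ we get
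\[
2\Theta\dot{\hat H}+\hat H^2+2a\dot D+D^2=2\dot H_f+H_f^2-\dot a^2-\dot\Theta^2 .
\]
Therefore
\begin{align*}
&R(\hat g,m)-R(g,m)-2a\dot D-D^2\\
&\qquad=\dot a^2+\dot\Theta^2+a^2|S|^2+|\nabla^\Sigma\log p|^2-|\nabla^\Sigma\log a|^2\\
&\qquad=\Theta^4\dot p^2+\Theta^2p^2|S|^2+\Theta^2(1+\Theta^2)|\nabla^\Sigma p|^2 .
\end{align*}
Since $|\nabla^2t|^2=\dot p^2+p^2|S|^2+2|\nabla^\Sigma p|^2$, assertion (ii) follows.

(c). Let $\Gamma$ be the difference of the Levi-Civita connections of $g'$ and $g$, and write $m=e^{-f'}\mu_{g'}$. Then $|\Gamma|\le C_n|\nabla\bk|$ and $\Gamma^l_{lj}=\partial_j(f'-f)$. The formula for the change of the Ricci tensor becomes
\[
(\Ric'_{f'}-\Ric_f)_{ij}=\nabla_l\Gamma^l_{ij}-\Gamma^l_{ij}\partial_lf-\Gamma^l_{is}\Gamma^s_{lj}.
\]
Contract with $g^{ij}+\bk^{ij}$ and integrate against $m$. The first two terms on the right contribute $-\int\Gamma^l_{ij}\nabla_l\bk^{ij}\,dm$, and (iii) follows.
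\end{proof}

For $\delta>0$ and $|s|<\delta$ let $\psi(s)=\frac{2\delta}{\pi}\tan\frac{\pi s}{2\delta}$. Thus
\begin{equation}\label{psi}
|\psi(s)|\ge|s|,\qquad \psi'=1+\frac{\pi^2}{4\delta^2}\psi^2 .
\end{equation}

\begin{lemma}\label{exist}
Let $M$ be closed and $\beta,\delta>0$. For every $v\in C^\infty(M)$ there is $u\in C^\infty(M)$ with $|u-v|<\delta$ and
\[
\dv\frac{\nabla u}{\sqrt{1+\beta|\nabla u|^2}}=\psi(u-v).
\]
\end{lemma}

\begin{proof}
We use the continuity method, replacing $v$ by $sv$ with $s\in[0,1]$. For $s=0$ take $u=0$. The linearized operator is invertible because $\psi'\ge1$. It remains to prove a priori bounds, which we write for $s=1$.

At a maximum of $u-v$ we have $du=dv$ and $\nabla^2u\le\nabla^2v$. Hence $\psi(u-v)$ is at most the left-hand side evaluated at $v$. Minima are treated in the same way, so $u-v$ stays in a compact subinterval of $(-\delta,\delta)$.

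Next use the notation of part (b) above, with $t=\sqrt\beta u$. At a positive maximum of $p$ we have $\dot a=0$, $\ddot a\le0$ and $L^\Sigma(1/p)\ge0$. By \eqref{jac},
\[
\sqrt\beta\,\psi'(u-v)\,(|du|-\nu v)=\dot D\le a\dot H_f\le|\Ric_f| .
\]
This bounds $|du|$. The equation is then uniformly elliptic, and the remaining estimates are standard \cite[Chapters 6 and 13]{GT}.
\end{proof}

\section{Deformation of metrics and maps}

\subsection{The deformation theorem}

In this section $M$ and $N$ are closed, $n=\dim M$, and the dimension of $N$ is arbitrary. For a map $F:M\to N$ and a $g$-orthonormal frame $(e_i)$ put
\[
\cK(dF)=\sum_{i,j}\big\langle R^N(dFe_i,dFe_j)dFe_j,dFe_i\big\rangle .
\]
Choosing a frame which diagonalizes $F^*g_N$, we see from \eqref{kappa} that
\begin{equation}\label{Kbound}
\cK(dF)\le\kappa(N)\,|F^*g_N|^2 .
\end{equation}

\begin{theorem}\label{deform}
Let $\alpha>\kappa(N)$ and $\eta>0$. For every metric $g$ on $M$ and every map $F:M\to N$, there are a metric $g'\ge g$ and a map $F'$ homotopic to $F$ such that
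\[
\|dF'\|_{g'}\le\eta\qquad\text{and}\qquad \lambda(g',0)\ge\lambda\big(g,\alpha|dF|_g^2\big)-\eta .
\]
\end{theorem}

\begin{remark}\label{model}
The following computation explains the threshold; it is not used in the proof. Fix $m$, let $\tau_m(F)=\tr\nabla dF-dF(\nabla f)$ be the weighted tension field, and consider
\[
\partial_tg=\alpha F^*g_N,\qquad \partial_tF=\tau_m(F).
\]
The first variation of $R(g,m)$ is $\dv\dv(\partial_tg)-\langle\Ric_f,\partial_tg\rangle$. Its Ricci term cancels the one in the Bochner formula for $F$, and we obtain
\[
\partial_t\big(R(g,m)-\alpha|dF|^2\big)=\alpha\big(|\nabla dF|^2+|\tau_m(F)|^2+\alpha|F^*g_N|^2-\cK(dF)\big).
\]
By \eqref{Kbound}, the right-hand side dominates a multiple of $|dF|^4$ when $\alpha>\kappa(N)$. This gain can be spent on increasing $\alpha$.
\end{remark}

To make a step of definite size, we need a large coupling constant where $dF$ is large, and the constant $\alpha$ where it is small. We therefore replace $\alpha|dF|^2$ by a slowly varying convex function of $|dF|^2$.

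\begin{lemma}\label{step}
Let $\alpha>\kappa(N)$. There are constants $\beta>\alpha$ and $\ep,c>0$, depending only on $n$, $N$ and $\alpha$, with the following property. Let $\tau>0$, and let $\phi\in C^\infty([0,\infty))$ satisfy
\begin{equation}\label{phi}
\alpha\le\phi'\le\beta,\qquad 0\le s\phi''(s)\le\ep,\qquad \phi'(s)=\beta\ \text{ for } s\ge\ep/\tau .
\end{equation}
If $\|dF\|_g^2\le4/(\beta\tau)$, then there are $g'\ge g$ and $F'$ homotopic to $F$ such that $\|dF'\|^2_{g'}\le2/(\beta\tau)$ and
\[
\lambda\big(g',\ \phi(|dF'|_{g'}^2)+c\tau|dF'|_{g'}^4\big)\ge\lambda\big(g,\phi(|dF|_g^2)\big).
\]
\end{lemma}

\begin{proof}
Replacing $g$ by $g/\tau$ and $\phi(s)$ by $\tau\phi(s/\tau)$, we may assume that $\tau=1$. Embed $N$ isometrically in $\R^q$, and let $\pi$ be the nearest point projection onto $N$.

Small numbers $\theta\le1/10$, $\delta$, $1/\beta$ and $\ep$ will be chosen in this order. Constants $C_0$ depend only on $n$ and the embedding. Constants $C$, and those implied in $O(\cdot)$, may also depend on $\alpha,\theta,\delta,\beta$, but not on $\ep$, $g$, $F$ or $\phi$.

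Put $e_0=|dF|_g^2$ and $\sigma=\lambda(g,\phi(e_0))$. Fix the minimizing measure $m$, so that $R(g,m)=\sigma+\phi(e_0)$.

\smallskip
(a) \emph{Graph deformations.} Let $g_0=g$. For $i=1,\dots,q$ in turn, let $u^i$ be given by Lemma \ref{exist} for $(g_{i-1},m)$ and $v=F^i$, and define
\[
g_i=g_{i-1}+\beta\,du^i\otimes du^i,\qquad p_i=|du^i|_{g_{i-1}},\qquad \Theta_i=(1+\beta p_i^2)^{-1/2},
\]
\[
X_i=\sqrt\beta\,\Theta_i\nabla^{g_{i-1}}u^i,\qquad D_i=\dv X_i=\sqrt\beta\,\psi(u^i-F^i).
\]
Write $U=(u^i)$, $D=(D_i)$ and $A=\sum du^i\otimes du^i$. Then $\hat g:=g_q=g+\beta A$. From now on, norms, traces and derivatives refer to $\hat g$ unless another metric is indicated. Put
\[
e=|dU|^2=\tr A,\qquad b=\phi'(e),\qquad \gamma=\beta-b\ \ge0 .
\]
Note that $\|dU\|^2\le1/\beta$, and that $\gamma=0$ where $e\ge\ep$. Define
\[
T=\beta\sum_i\Theta_i^4\big|\nabla^2_{g_{i-1}}u^i\big|^2_{g_{i-1}},\qquad \cE=2\sum_idD_i(X_i)+\beta(e_0-e)+\theta|D|^2 .
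\]
Apply Proposition \ref{formulas}(ii) $q$ times, and use the convexity inequality $\phi(e_0)\ge\phi(e)+b(e_0-e)$. This gives
\begin{equation}\label{s1}
R(\hat g,m)\ge\sigma+\phi(e)+\frac b\beta\big(\cE-\theta|D|^2\big)+\frac{2\gamma}\beta\sum_idD_i(X_i)+|D|^2+T .
\end{equation}

We now bound $\cE$ from below. We have $du^i(X_i)\ge0$ and $|dF^i(X_i)|\le2/\sqrt\beta$. Thus \eqref{psi} gives, for $\beta\ge\pi^2/(\theta\delta^2)$,
\[
2\,dD_i(X_i)\ge2\sqrt\beta\,(du^i-dF^i)(X_i)-4(\psi'-1)\ge2\beta\Theta_i\langle du^i,du^i-dF^i\rangle_{g_{i-1}}-\theta D_i^2 .
\]
Since $g_j^{-1}=g_{j-1}^{-1}-X_j\otimes X_j$,
\[
e_0=\sum_i|dF^i|^2_{g_{i-1}}+\sum_{j<i}dF^i(X_j)^2,\qquad e=\sum_i\Theta_i^2p_i^2-\sum_{j>i}du^i(X_j)^2 .
\]
Let $r_i=|dF^i-\Theta_i\,du^i|_{g_{i-1}}$. Completing the square leaves the term $2\Theta_i(1-\Theta_i)p_i^2$, which is at least $\beta(\Theta_ip_i)^4\ge\beta|du^i|^4$. Hence
\begin{equation}\label{s2}
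\cE\ge\beta\sum_i\big(r_i^2+\beta|du^i|^4\big)+\beta\sum_{j<i}dF^i(X_j)^2+\beta\sum_{j>i}du^i(X_j)^2\ \ge\ \frac{\beta^2e^2}{q}.
\end{equation}

\smallskip
(b) \emph{The region of small energy.} Let
\[
\Lambda=\{e\le2\ep\},\qquad J^2=|\nabla^2U|^2+|D|^2+e^2 .
\]
We claim that, on $\Lambda$,
\begin{equation}\label{s3}
T\ge\beta|\nabla^2U|^2-C\ep J^2,\qquad |\sqrt\beta\,LU-D|\le C\ep J,\qquad \cE\ge\beta^2|A|^2-C\ep J^2 .
\end{equation}
On $\Lambda$ all the metrics $g_i$ agree up to factors $1+O(e)$, and $|X_i|\le C\sqrt e$. The connections of $g_j$ and $g_{j-1}$ differ by $\beta\Theta_j^2\,\nabla^{g_{j-1}}u^j\otimes\nabla^2_{g_{j-1}}u^j$. Therefore
\[
\big|\nabla^2u^i-\nabla^2_{g_{i-1}}u^i\big|\le Ce\sum_j\big|\nabla^2_{g_{j-1}}u^j\big| ,
\]
which gives the first estimate when $\ep$ is small. For the second, write
\[
\sqrt\beta\,\nabla u^i=X_i+(\Theta_i^{-1}-1)X_i-\sqrt\beta\sum_{j\ge i}du^i(X_j)X_j
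\]
and take the divergence. The coefficients $\Theta_i^{-1}-1$ and $du^i(X_j)$ are $O(e)$, and their gradients are $O(\sqrt e\,J)$. For the third, note that
\[
du^i(X_j)=\sqrt\beta\,\langle du^i,du^j\rangle+O(e^2),\qquad dF^i(X_j)^2\ge\Theta_i^2du^i(X_j)^2-Ce^{3/2}r_i .
\]
Insert these into \eqref{s2}, absorb $e^{3/2}r_i$ into $r_i^2$ at the cost of $Ce^3$, and use $|A|^2=\sum_{i,j}\langle du^i,du^j\rangle^2$. This proves \eqref{s3}. Moreover, \eqref{phi} and $|\nabla e|\le2\sqrt e\,J$ give
\begin{equation}\label{s4}
\sqrt e\,|\nabla\gamma|=\sqrt e\,|\nabla b|\le2\ep J .
\end{equation}

\smallskip
(c) \emph{Undoing part of the stretching.} Define $g'$ by
\[
g'^{-1}=\hat g^{-1}+\bk,\qquad \bk=\gamma\sum_i\nabla u^i\otimes\nabla u^i .
\]
The tensor $\bk$ is supported in $\Lambda$, and satisfies $|\bk|\le\beta\ep$ and $|\nabla\bk|^2\le C\ep J^2$. In an eigendirection of $A$ with eigenvalue $a$, the metrics $g$ and $g'$ equal $(1-\beta a)\hat g$ and $(1+\gamma a)^{-1}\hat g$. So $g'\ge g$.

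Let $w$ be any smooth positive function. Apply Proposition \ref{formulas}(iii) to $(\hat g,w^2m)$. Evaluate its Ricci term by \eqref{boch}, for the measure $w^2m$ and the fields $\nabla u^i$ and $\gamma\nabla u^i$. The divergence of $\nabla u^i$ for this measure is $Lu^i+2\langle\nabla u^i,\nabla w\rangle/w$. The terms containing $\nabla\gamma$ but not $\nabla w$ are $O(\ep J^2w^2)$ by \eqref{s3} and \eqref{s4}. The terms linear in $\nabla w$ are $O(\sqrt\ep\,Jw|\nabla w|)$, and those quadratic in $\nabla w$ are non-negative. Thus
\begin{align*}
\cF(g',w^2m)-\cF(\hat g,w^2m)&\ge\int\Big[\big(\gamma|LU|^2-\gamma|\nabla^2U|^2-C\ep J^2\one_\Lambda\big)w^2-|\nabla w|^2\Big]dm\\
&\ge\int\Big[\Big(\frac\gamma\beta\big(|D|^2-T\big)-C\ep J^2\one_\Lambda\Big)w^2-|\nabla w|^2\Big]dm .
\end{align*}
In the same way, an integration by parts gives
\[
\int\frac{2\gamma}\beta\sum_idD_i(X_i)\,w^2\,dm\ge\int\Big[\Big(-\frac{2\gamma}\beta|D|^2-C\ep J^2\one_\Lambda\Big)w^2-|\nabla w|^2\Big]dm .
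\]
Combining these two estimates with \eqref{form} and \eqref{s1}, we obtain
\begin{equation}\label{s5}
\cF(g',w^2m)\ge\int\Big[2|\nabla w|^2+\Big(\sigma+\phi(e)+\frac b\beta\big(\cE+(1-\theta)|D|^2+T\big)-C\ep J^2\one_\Lambda\Big)w^2\Big]dm .
\end{equation}

\smallskip
(d) \emph{Projection to the target.} Since $|U-F|<\sqrt q\,\delta$, for small $\delta$ the map $F'=\pi\circ U$ is well defined and homotopic to $F$. The field $Y=U-F'$ is normal to $N$, and by \eqref{psi},
\[
|Y|\le|U-F|\le\min\big\{\sqrt q\,\delta,\ |D|/\sqrt\beta\big\}.
\]
For small $\delta$ we also have
\begin{equation}\label{s6}
A':=F'^*g_N\le(1+C_0|Y|)^2A\le(1+\theta)^2A .
\end{equation}
Hence $\|dF'\|_{g'}^2\le(1+\theta)^2(1+\beta\ep)/\beta\le2/\beta$, as required.

Let $\Pi=\mathrm{II}(dF',dF')$, where $\mathrm{II}$ is the second fundamental form of $N\subset\R^q$. Thus $\Pi$ is the normal part of $\nabla^2F'$, and $|\Pi|+|\tr\Pi|\le C_0|A|$. The Gauss equation, \eqref{Kbound} and \eqref{s6} give
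\begin{equation}\label{s7}
|\tr\Pi|^2-|\Pi|^2=\cK(dF')\le(1+\theta)^4\kappa(N)|A|^2 .
\end{equation}
Since $Y$ is normal, $\langle dF',dY\rangle=-\langle Y,\tr\Pi\rangle$. Therefore $e':=|dF'|^2_{g'}$ satisfies
\[
e'=e+y-|dY|^2,\qquad y:=2\langle Y,\tr\Pi\rangle+\langle\bk,A'\rangle .
\]
For small $\delta$ and $\ep$ we have $|y|\le e/2$. Outside $\Lambda$, the function $\phi$ is affine between $e$ and $e+y$. On $\Lambda$, the second-order Taylor remainder is at most $\ep y^2/e\le C\ep J^2$. So
\[
\phi(e')\le\phi(e+y)-\alpha|dY|^2\le\phi(e)+by-\alpha|dY|^2+C\ep J^2\one_\Lambda .
\]
By \eqref{s6}, $\langle\bk,A'\rangle\le\gamma|A|^2+C\ep J^2\one_\Lambda$. Applying Young's inequality to $\langle Y,\tr\Pi\rangle$, we arrive at
\begin{equation}\label{s8}
\phi(e')\le\phi(e)-\alpha|dY|^2+(1-2\theta)\frac b\beta|D|^2+\frac{b\,|\tr\Pi|^2}{1-2\theta}+b\gamma|A|^2+C\ep J^2\one_\Lambda .
\end{equation}

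\smallskip
(e) \emph{The normal part of the Hessian.} Choose a smooth function $\chi$ with values in $[0,1]$, equal to $1$ on $[0,\ep]$ and to $0$ on $[2\ep,\infty)$, with $|\chi'|\le2/\ep$. Put $\zeta=(1-\theta)\,b\,\chi(e)$. Since $\langle\nabla^2F',\Pi\rangle=|\Pi|^2$,
\[
|\nabla^2U|^2\ge2\langle\nabla^2U,\Pi\rangle-|\Pi|^2=|\Pi|^2+2\langle\nabla^2Y,\Pi\rangle .
\]
On $\Lambda$ we have $|\nabla^2F'|+|LF'|\le CJ$, by the chain rule and \eqref{s3}. With \eqref{s4}, this gives $|\dv(\zeta\Pi)|\le C\sqrt e\,J$. Hence
\begin{align*}
\Big|\int2\zeta\langle\nabla^2Y,\Pi\rangle w^2\,dm\Big|&\le C\int_\Lambda|dY|\big(\sqrt\ep\,Jw^2+\ep w|\nabla w|\big)\,dm\\
&\le\int\Big[\big(\alpha|dY|^2+C\ep J^2\one_\Lambda\big)w^2+|\nabla w|^2\Big]dm
\end{align*}
for small $\ep$. It follows that
\begin{equation}\label{s9}
\int\Big[\big(\zeta|\nabla^2U|^2+\alpha|dY|^2\big)w^2+|\nabla w|^2\Big]dm\ge\int\big(\zeta|\Pi|^2-C\ep J^2\one_\Lambda\big)w^2\,dm .
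\end{equation}

\smallskip
(f) \emph{Conclusion.} By \eqref{s5}, \eqref{s8} and \eqref{s9},
\[
\cF(g',w^2m)-\int\phi(e')w^2\,dm\ge\int(\sigma+P)\,w^2\,dm,
\]
where
\[
P=\frac b\beta\big(\cE+\theta|D|^2+T\big)-\zeta|\nabla^2U|^2+\zeta|\Pi|^2-\frac{b\,|\tr\Pi|^2}{1-2\theta}-b\gamma|A|^2-C\ep J^2\one_\Lambda .
\]
Outside $\Lambda$ we have $b=\beta$ and $\gamma=\zeta=0$. There \eqref{s2} gives $P\ge(\beta^2/q-C_0\beta)e^2\ge e^2$ for large $\beta$. On $\Lambda$ we use \eqref{s3} and $\beta-\gamma=b$ to get
\[
P\ge\theta b\Big(\frac{|D|^2}\beta+|\nabla^2U|^2\Big)+b\Big[b|A|^2+(1-\theta)\chi(e)|\Pi|^2-\frac{|\tr\Pi|^2}{1-2\theta}\Big]-C\ep J^2 .
\]
Where $e\le\ep$, inequality \eqref{s7} shows that the bracket is at least $(\alpha-\kappa(N)-C_0\theta)|A|^2$. Where $e>\ep$, we have $b=\beta$, and the bracket is at least $(\beta-C_0)|A|^2$. For small $\theta$ and large $\beta$, it is therefore at least $\frac12(\alpha-\kappa(N))|A|^2$ in both cases. Since $|A|^2\ge e^2/n$, we obtain $P\ge(c_1-C\ep)J^2$ on $\Lambda$, with $c_1>0$ independent of $\ep$.

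Now fix $\ep$ small. As $e'\le3e/2$, there is $c>0$ such that $P\ge ce'^2$ on all of $M$. Since $w$ was arbitrary, $\lambda(g',\phi(e')+ce'^2)\ge\sigma$.
\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Theorem \ref{deform}]
Let $\beta,\ep,c$ be as in Lemma \ref{step}, and let $s_0>\max|dF|_g^2$. Since $\int^\infty ds/s=\infty$, there is a smooth convex function $\phi$ such that $\phi(s)=\alpha s$ on $[0,s_0]$, $s\phi''\le\ep$, and $\phi'=\beta$ for all large $s$. Fix $\tau$ so small that \eqref{phi} holds and $s_0\le4/(\beta\tau)$.

For an integer $K\ge1$ and $0\le j\le K$, put $\phi_j(s)=(1-j/K)\phi(s)+(j/K)\beta s$. Each $\phi_j$ satisfies \eqref{phi}, and
\[
\phi_{j+1}(s)\le\phi_j(s)+\frac{\beta s}K\le\phi_j(s)+c\tau s^2+\frac{\beta^2}{4c\tau K^2}.
\]
Apply Lemma \ref{step} with $\phi_0,\dots,\phi_{K-1}$ in turn. The Lipschitz hypothesis is preserved at each step. We obtain $\bar g\ge g$ and $\bar F$ homotopic to $F$, with $\|d\bar F\|^2_{\bar g}\le2/(\beta\tau)$ and
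\[
\lambda\big(\bar g,\beta|d\bar F|_{\bar g}^2\big)\ge\lambda\big(g,\alpha|dF|_g^2\big)-\frac{\beta^2}{4c\tau K}.
\]
Choose $K$ so that the last term is at most $\eta$.

The function $\beta s$ satisfies \eqref{phi} for every value of $\tau$. We may therefore apply the lemma again with this function and with $2\tau,4\tau,8\tau,\dots$ in place of $\tau$. Each application halves the bound on the squared Lipschitz constant, and does not decrease $\lambda(\cdot,\beta|d\,\cdot|^2)$. After finitely many steps the Lipschitz constant is at most $\eta$. Finally, $\lambda(g',0)\ge\lambda(g',\beta|dF'|^2_{g'})$.
\end{proof}

\section{Dimension descent and its applications}

\subsection{Dimension descent}

Fix a smooth non-decreasing function $\omega:(-\infty,1)\to[0,\infty)$ which vanishes on $(-\infty,0]$ and equals $(1-t)^{-2}$ near $t=1$. Then $\omega'\le C(1+\omega)^{3/2}$.

We use the standard theory of sets minimizing perimeter minus the integral of a smooth function; see \cite[Part III]{Ma}. In a $k$-dimensional manifold, the boundary of such a set is a smooth hypersurface outside a closed set of Hausdorff dimension at most $k-8$, which is empty for $k\le7$. For $k\ge2$ a smooth weight can be absorbed by a conformal change, and the case $k=1$ is elementary.

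\begin{proposition}\label{descent}
Let $(M,g)$ be an oriented manifold of dimension $k\ge1$, not necessarily connected or complete, and let $f\in C^\infty(M)$. Let $\Omega\subset M$ be open and relatively compact. Suppose that
\begin{itemize}
\item[(i)] $h_0,\xi:M\to\R^k$ are smooth, and $|\xi|=1$ near $\partial\Omega$;
\item[(ii)] $\rho:\Omega\to[0,\infty)$ is smooth and proper, and $|\nabla\rho|\le C(1+\rho)^{3/2}$;
\item[(iii)] the map $h=h_0+\rho\xi$ satisfies $Q:=R_f+|h|^2-2|dh|_1>0$ on $\Omega$.
\end{itemize}
Then $\deg(\xi,\Omega,0)=0$.
\end{proposition}

\begin{proof}
We argue by induction on $k$. Write $h=(h_1,h')$ and $\xi=(\xi_1,\xi')$ according to $\R^k=\R\times\R^{k-1}$. For large $B$ we have $|\xi|=1$ and $Q\ge B^2/2$ on $\{\rho\ge B\}$. In particular, $Q\ge Q_0$ on $\Omega$ for some $Q_0>0$. Let $\Omega_B=\{B\le\rho\le8B\}$.

\smallskip
(a) \emph{The $\mu$-bubble.} Let $E$ minimize
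\[
\int_{\partial^*E\cap\{\rho<16B\}}e^{-f}-\int_Eh_1e^{-f}
\]
among all subsets of $\{\rho<16B\}$. A minimizer exists by compactness in $BV_{\rm loc}$ and lower semicontinuity.

Let $x\in\Omega_B$ with $\xi_1(x)\ge1/4$, and put $r=16(k+1)/B$. By (ii), for large $B$ the ball $B_r(x)$ lies in $\{\rho<16B\}$, and $h_1>(k+1)/r$ on it. The field $\nabla\operatorname{dist}(x,\cdot)^2/(2r)$ has norm at most $1$ on this ball and equals the outer normal on its boundary. Its weighted divergence is at most $(k+1)/r$. By the divergence theorem, adding $B_r(x)$ to $E$ would lower the functional unless $B_r(x)\subset E$ up to a null set. Points with $\xi_1\le-1/4$ are treated in the same way. Thus
\begin{equation}\label{confine}
\Omega_B\cap\{\xi_1\ge\tfrac14\}\subset\operatorname{int}E,\qquad \Omega_B\cap\{\xi_1\le-\tfrac14\}\cap\overline E=\emptyset .
\end{equation}

Let $\Sigma$ be the regular part of $\partial E$ in $\{\rho<8B\}$. Let $\mathcal S$ be the compact set of singular points of $\partial E$ in $\{\rho\le8B\}$. On $\Sigma$ we have $H_f=h_1$, and the operator $-L^\Sigma-|S|^2-\Ric_f(\nu,\nu)-\nu h_1$ is non-negative. It therefore has a smooth positive supersolution $\ell$. On a compact component we take the first eigenfunction, and on a non-compact component a positive solution \cite{FCS}. For this speed, \eqref{jac} gives $\dot H_f\ge\nu h_1$. Since $|dh|_1\ge|\nu h_1|+|d^\Sigma h'|_1$, formula \eqref{gauss} yields
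\begin{equation}\label{slice}
R^\Sigma_{f-\log\ell}+|h'|^2-2|d^\Sigma h'|_1\ge Q+|\nabla^\Sigma\log\ell|^2 .
\end{equation}

\smallskip
(b) \emph{The degree.} Suppose first that $k\ge2$. Since $\xi'(\mathcal S)$ is a compact null set, we can choose $y_0\in\R^{k-1}$ and $\delta_0\in(0,1/8)$ such that $|y_0|<1/8$ and $|\xi'-y_0|\ge2\delta_0$ on $\mathcal S$. Let $\vartheta$ be a $(k-1)$-form of integral one supported in $\{|y-y_0|<\delta_0\}$. If $k=1$, put $\vartheta=1$.

Let $\zeta$ be a smooth function equal to $0$ on $(-\infty,-1/4]$ and to $1$ on $[1/4,\infty)$. The form $d\zeta\wedge\vartheta$ on $\R^k$ has integral one and is supported in the open unit ball. By \eqref{confine}, the form $(\one_E-\zeta(\xi_1))\,\xi'^*\vartheta$ vanishes on $\Omega_B$. Stokes' formula on $\{\rho<8B\}$ gives
\begin{equation}\label{degree}
\int_\Sigma\xi'^*\vartheta=\pm\int_\Omega\xi^*(d\zeta\wedge\vartheta)=\pm\deg(\xi,\Omega,0).
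\end{equation}
If $k=1$, then \eqref{slice} reads $0\ge Q>0$ at every point of $\Sigma$. So $\Sigma$ is empty and the degree vanishes.

From now on $k\ge2$, and all derivatives are taken along $\Sigma$. Let $\hat\xi$ be a smooth positive multiple of $\xi'-y_0$ which has unit length where $|\xi'-y_0|\ge\delta_0$. On $\Sigma\cap\Omega_B$ we have $|\xi_1|\le1/4$, hence $|\xi'-y_0|\ge3/4$. For large $B$, it follows that $\langle\hat\xi,h'\rangle\ge0$ and $|d\hat\xi|_1\le C$ there, with $C$ independent of $B$ and $y_0$. Put $\rho_1=B\,\omega(\rho/B-1)$ on $\{\rho<2B\}$. This function vanishes on $\{\rho\le B\}$, and by (ii),
\begin{equation}\label{I1}
I_1:=\rho_1^2-2|\nabla\rho_1|-2C\rho_1\ge-B^2/4
\end{equation}
for large $B$. We now fix $B$, $E$ and $\hat\xi$. Constants $C_*$ may depend on all the choices made so far.

\smallskip
(c) \emph{The singular set.} If $\mathcal S=\emptyset$, put $v=1$ and $\rho_2=\rho_3=0$, and go to (d). Otherwise $k\ge8$; let $p=k-4$. Embed a neighborhood of $\{\rho\le8B\}$ isometrically in a Euclidean space. Given $\ep>0$, cover $\mathcal S$ by finitely many open Euclidean balls, with centers $x_j\in\mathcal S$ and radii $r_j$, such that $\sum r_j^{p-2}\le\ep$. This is possible because $p-2>k-8$. Put
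\[
s_j=|x-x_j|,\qquad v=1+\sum_jr_j^{p-2}s_j^{-p}.
\]
The mean curvature of $\Sigma$ in the Euclidean space is bounded, and $\dim\Sigma=p+3$. Hence
\[
-L^\Sigma s_j^{-p}\ge p(1-C_*s_j)s_j^{-p-2}\ge s_j^{-p-2}-C_* .
\]
By H\"older's inequality, $\sum r_j^{p-2}s_j^{-p-2}\ge\ep^{-2/p}(v-1)^{1+2/p}$. Therefore
\begin{equation}\label{super}
-L^\Sigma v/v\ge\tfrac12\ep^{-2/p}\one_{\{v\ge2\}}-C_*\ep .
\end{equation}
For small $\ep$, the set $\{v\ge2\}$ contains the balls $\{s_j\le2r_j\}$. It also lies within Euclidean distance $\ep^{1/p}$ of $\mathcal S$, so $|\xi'-y_0|\ge\delta_0$ on it.

Let $\rho_2\ge0$ be a fixed smooth function of $v$ which vanishes for $v\le2$ and equals $v^{2/3}$ for $v\ge3$. For $v\ge3$ we have $2|\nabla\rho_2|\le\frac89\rho_2^2+\frac12|\nabla\log v|^2$. Thus, on $\{v\ge2\}$,
\[
\rho_2^2-2|\nabla\rho_2|+\tfrac12|\nabla\log v|^2\ge\tfrac19v^{4/3}-C_* .
\]
Where $s_j>r_j$ for all $j$, let $\rho_3=\sum_jr_j^{-1}\omega(2-s_j/r_j)$. This function is supported in $\{v\ge2\}$. From $\omega'\le\frac14\omega^2+C$ we get
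\[
|\nabla\rho_3|\le\tfrac14\rho_3^2+C\sum_jr_j^{-2}\one_{\{s_j\le2r_j\}}\le\tfrac14\rho_3^2+C_*v .
\]
The term $v^{4/3}$ absorbs $C_*v$ and $C_*\rho_2$ up to a constant, and \eqref{super} absorbs this constant when $\ep$ is small. Consequently, for any given $C_*'$,
\begin{equation}\label{I2}
I_2:=-\frac{L^\Sigma v}v+\frac12|\nabla\log v|^2+\sum_{i=2,3}\big(\rho_i^2-2|\nabla\rho_i|-C_*'\rho_i\big)\ge-C_*\ep
\end{equation}
for all sufficiently small $\ep$. We take $C_*'=2\sup_\Sigma(|h'|+|d\hat\xi|_1)$.

\smallskip
(d) \emph{The induction step.} On $\Sigma$ define
\[
\hat\Omega=\{\rho<2B,\ s_j>r_j\text{ for all }j\},\qquad \hat\rho=\rho_1+\rho_2+\rho_3,
\]
\[
\hat h=h'+\hat\rho\,\hat\xi,\qquad \hat f=f-\log\ell-\tfrac12\log v .
\]
The set $\hat\Omega$ is relatively compact in $\Sigma$, and conditions (i) and (ii) hold for these data. Completing a square gives
\[
R^\Sigma_{\hat f}+|\nabla\log\ell|^2\ge R^\Sigma_{f-\log\ell}-\frac{L^\Sigma v}v+\frac12|\nabla\log v|^2 ,
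\]
where $L^\Sigma$ still refers to the weight $f$. Moreover, $|\hat\xi|=1$ on the support of $\hat\rho$, so
\[
|\hat h|^2-2|d\hat h|_1\ge|h'|^2-2|dh'|_1+\sum_{i=1}^3\Big(\rho_i^2-2|\nabla\rho_i|+2\rho_i\big(\langle\hat\xi,h'\rangle-|d\hat\xi|_1\big)\Big).
\]
By \eqref{slice}, \eqref{I1} and \eqref{I2},
\[
R^\Sigma_{\hat f}+|\hat h|^2-2|d\hat h|_1\ge Q+I_1+I_2\ge\min\{Q_0,B^2/4\}-C_*\ep>0
\]
for small $\ep$. Hence $\deg(\hat\xi,\hat\Omega,0)=0$ by induction. Finally, $\xi'^*\vartheta$ vanishes on $\Sigma\cap\Omega_B$ and on the balls $\{s_j\le2r_j\}$. So the left-hand side of \eqref{degree} equals $\deg(\hat\xi,\hat\Omega,0)$, and the proof is complete.
\end{proof}

\subsection{The sharp spectral inequality}

\begin{theorem}\label{main}
Let $(M,g)$ and $(N,g_N)$ be closed oriented Riemannian manifolds of the same dimension $n$, and let $F:M\to N$ have non-zero degree. Then
\[
\lambda\big(g,\kappa(N)|dF|^2\big)\le0 .
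\]
If $\kappa(N)>0$, equality holds if and only if $\Ric_N=\kappa(N)g_N$ and $F$ is a totally geodesic covering map.
\end{theorem}

\begin{proof}
(a) \emph{The inequality.} Suppose that it fails. Then $\lambda(g,\alpha|dF|^2)=2\sigma>0$ for some $\alpha>\kappa(N)$. Let $0<\eta<\sigma$. By Theorem \ref{deform}, there are a metric $g'$, a function $f$ and an $\eta$-Lipschitz map $F'$ homotopic to $F$, such that the weighted scalar curvature of $(g',f)$ is at least $\sigma$.

Fix a chart of $N$ containing the closed unit ball $\overline{\mathbb B}\subset\R^n$. Choose a smooth map $\xi_N:N\to\R^n$ which on $\overline{\mathbb B}$ is a positive multiple of the coordinate $y$, and which equals $y/|y|$ for $1/2\le|y|\le1$ and slightly beyond. Put
\[
\Omega=F'^{-1}(\mathbb B),\qquad \xi=\xi_N\circ F',\qquad \rho=\omega(2|y\circ F'|-1),\qquad h=\rho\xi .
\]
Then $Q\ge\sigma+\rho^2-C\eta(1+\rho)^{3/2}$, where $C$ depends only on the choices made on $N$. This is positive for small $\eta$. Proposition \ref{descent} now gives $\pm\deg F=\deg(\xi,\Omega,0)=0$, a contradiction.

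(b) \emph{The case of equality.} Write $\kappa=\kappa(N)>0$, and suppose that equality holds. By (a), the pair $(g,F)$ maximizes the simple eigenvalue $\lambda(g,\kappa|dF|^2)$ among nearby pairs. Let $m=e^{-f}\mu_g$ be the minimizing measure. The first variations in $g$ and in $F$ give
\[
\Ric_f=\kappa F^*g_N,\qquad \tau_m(F)=0 .
\]
The Bochner formula for maps, integrated against $m$, yields
\[
0=\int\big(|\nabla dF|^2+\kappa|F^*g_N|^2-\cK(dF)\big)\,dm .
\]
By \eqref{Kbound}, $\nabla dF=0$. So $F$ has constant rank, which equals $n$ because $\deg F\ne0$. Thus $F$ is a covering map which preserves the Levi-Civita connections, and $\Ric_g=F^*\Ric_N$. The equation $\tau_m(F)=0$ becomes $dF(\nabla f)=0$. Hence $f$ is constant and $\Ric_N=\kappa g_N$.

Conversely, under the stated conditions $R_g=\tr_gF^*\Ric_N=\kappa|dF|^2$, so the eigenvalue is zero.
\end{proof}

\begin{remark}\label{spin}
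Theorem \ref{deform} places no restriction on the dimensions, so it can be combined with other obstructions. For example, the inequality of Theorem \ref{main} also holds if $M$ is spin, $N$ is oriented, $\dim M\ge\dim N$, and the regular fibers of $F$ have non-zero $\hat A$-genus. If $\dim N$ is odd, multiply $N$ by a circle and $M$ by a long circle after the deformation. Then choose a bundle on the target whose reduced Chern character is a non-zero class of top degree. As in \cite{GL}, there is a harmonic spinor which is either untwisted or twisted by the pull-back of this bundle. The Lichnerowicz formula and Kato's inequality give $\lambda(g',0)\le C\eta^2$, which replaces Proposition \ref{descent} in part (a).
\end{remark}

\subsection{Extremality and rigidity}

A compact \emph{normal homogeneous space} is a quotient $G/K$, where $G$ is a compact connected Lie group, $K$ is a closed subgroup, and the metric is induced by a bi-invariant metric on $G$.

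\begin{theorem}\label{rigid}
Let $(N,g_N)$ be a closed oriented manifold of one of the following types.
\begin{itemize}
\item[(i)] It has non-negative sectional curvature and parallel Ricci tensor. This includes all Einstein manifolds of non-negative sectional curvature, all compact symmetric spaces and all compact Lie groups with bi-invariant metrics.
\item[(ii)] It is a normal homogeneous space.
\end{itemize}
Let $(M,g)$ be a closed oriented manifold of the same dimension, and let $F:M\to N$ be a $1$-Lipschitz map of non-zero degree with $R_g\ge R_N$. Then $R_g=R_N$. If moreover $\Ric_N>0$, then $F$ is a Riemannian covering.
\end{theorem}

Here $R_N$ is a constant in both cases. Taking $F$ to be the identity, after passing to the oriented double cover if necessary, we see that all these metrics are length extremal. Those with positive Ricci curvature are length rigid.

\begin{proof}
(a) \emph{Type (i).} If $K_N\ge0$, the inequality $2a_ia_j\le a_i^2+a_j^2$ gives
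\[
\sum_{i\ne j}K_N(v_i,v_j)a_ia_j\le\sum_i\Ric_N(v_i,v_i)a_i^2 .
\]
So $\kappa(N)$ is at most the largest eigenvalue of the Ricci tensor.

For $\ep>0$ consider the metric $g_\ep=\Ric_N+\ep g_N$. The eigenspaces of $\Ric_N$ are parallel, so $g_\ep$ is locally obtained by rescaling the factors of a Riemannian product. It therefore has non-negative sectional curvature, and its Ricci tensor is $\Ric_N\le g_\ep$. Hence $\kappa(N,g_\ep)\le1$. Applying Theorem \ref{main} to $g_\ep$ and letting $\ep\to0$, we obtain
\begin{equation}\label{ricci}
\lambda\big(g,\tr_gF^*\Ric_N\big)\le0
\end{equation}
for every map of non-zero degree. If $F$ is $1$-Lipschitz and $R_g\ge R_N$, then $R_g\ge R_N\ge\tr_gF^*\Ric_N$. So \eqref{ricci} forces
\begin{equation}\label{equal}
R_g=R_N=\tr_gF^*\Ric_N .
\end{equation}
If $\Ric_N>0$, the last equality means that all singular values of $dF$ are equal to $1$. Thus $F$ is a local isometry, and hence a Riemannian covering.

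(b) \emph{Type (ii).} Regard $G\to N=G/K$ as a principal $K$-bundle. Its connection is the orthogonal complement of the fibers; let $\Phi$ be its curvature. Give the pull-back bundle $\tilde M=F^*G$ the metric $\tilde g$ determined by $g$, the pulled-back connection and the same metric on $K$.

The natural map $\tilde F:\tilde M\to G$ is isometric on the fibers and preserves the horizontal spaces, so it is $1$-Lipschitz. It has the same degree as $F$. We pass to a component of $\tilde M$ on which the degree is non-zero; this component still projects onto $M$. By O'Neill's formula,
\[
R_{\tilde g}=R_g+R_K-\tfrac12\sum_{i<j}|F^*\Phi(e_i,e_j)|^2,\qquad R_G=R_N+R_K-\tfrac12\sum_{i<j}|\Phi(v_i,v_j)|^2 .
\]
Choose the orthonormal bases so that $dFe_i=s_iv_i$, with $0\le s_i\le1$. We find that $R_{\tilde g}-R_G\ge R_g-R_N\ge0$. Since $G$ is of type (i), identity \eqref{equal} holds for $\tilde F$. In particular, $R_g=R_N$.

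If some $s_i<1$, then \eqref{equal} for $\tilde F$ shows that the Ricci curvature of $G$ vanishes on the horizontal lift of $v_i$. This lift then corresponds to a central element of the Lie algebra, and O'Neill's formula gives $\Ric_N(v_i,v_i)=0$. So if $\Ric_N>0$, all the $s_i$ are equal to $1$, and $F$ is a Riemannian covering.
\end{proof}

\begin{remark}
Where they apply, the Dirac operator methods of \cite{Ll,GS} need only that $F$ does not increase areas. Our argument uses the convexity of $|dF|^2$, and it does not decide whether Lie groups are extremal in that stronger sense. On the other hand, \eqref{ricci} requires neither a Lipschitz bound on $F$ nor a pointwise bound on $R_g$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{HA}
\emph{Positive scalar curvature and higher $\widehat A$-genera}. Preprint, arXiv:2612.11678, 2026.

\bibitem{BG}
R.~G. Bettiol and M.~J. Goodman.
Extremality and rigidity for scalar curvature in dimension four.
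\emph{Selecta Math. (N.S.)}, 30, 2024.

\bibitem{BZ}
Y.~Bi and J.~Zhu.
Positive scalar curvature obstructions via singular dimension descent.
arXiv:2606.20528, 2026.

\bibitem{BW}
S.~Brendle and Y.~Wang.
A dimension descent scheme for the positive mass theorem in arbitrary dimension.
arXiv:2604.08473, 2026.

\bibitem{Ch}
L.-J. Cheng.
Diffusion semigroup on manifolds with time-dependent metrics.
\emph{Forum Math.}, 29, 2017.

\bibitem{FCS}
D.~Fischer-Colbrie and R.~Schoen.
The structure of complete stable minimal surfaces in 3-manifolds of non-negative scalar curvature.
\emph{Comm. Pure Appl. Math.}, 33:199--211, 1980.

\bibitem{GT}
D.~Gilbarg and N.~S. Trudinger.
\emph{Elliptic Partial Differential Equations of Second Order}.
Springer, Berlin, 2001.

\bibitem{GS}
S.~Goette and U.~Semmelmann.
Scalar curvature estimates for compact symmetric spaces.
\emph{Differential Geom. Appl.}, 16:65--78, 2002.

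\bibitem{G18}
M.~Gromov.
A dozen problems, questions and conjectures about positive scalar curvature.
In \emph{Foundations of Mathematics and Physics One Century after Hilbert}. Springer, Cham, 2018.

\bibitem{G23}
M.~Gromov.
Four lectures on scalar curvature.
In \emph{Perspectives in Scalar Curvature}, Vol.~1. World Scientific, 2023.

\bibitem{GL}
M.~Gromov and H.~B. Lawson.
Spin and scalar curvature in the presence of a fundamental group. I.
\emph{Ann. of Math. (2)}, 111:209--230, 1980.

\bibitem{Kr}
W.~Kramer.
The scalar curvature on totally geodesic fiberings.
\emph{Ann. Global Anal. Geom.}, 18:589--600, 2000.

\bibitem{LT}
M.-C. Lee and L.-F. Tam.
Rigidity of Lipschitz map using harmonic map heat flow.
arXiv:2207.11017, 2022.

\bibitem{LUY}
M.~Lesourd, R.~Unger and S.-T. Yau.
The positive mass theorem with arbitrary ends.
\emph{J. Differential Geom.}, 128, 2024.

\bibitem{Li}
M.~Listing.
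Scalar curvature on compact symmetric spaces.
arXiv:1007.1832, 2010.

\bibitem{Ll}
M.~Llarull.
Sharp estimates and the Dirac operator.
\emph{Math. Ann.}, 310:55--71, 1998.

\bibitem{Ma}
F.~Maggi.
\emph{Sets of Finite Perimeter and Geometric Variational Problems}.
Cambridge University Press, 2012.

\bibitem{MO}
M.~Min-Oo.
Scalar curvature rigidity of certain symmetric spaces.
In \emph{Geometry, Topology, and Dynamics}, CRM Proc. Lecture Notes 15. Amer. Math. Soc., 1998.

\bibitem{Mu}
R.~M\"uller.
Ricci flow coupled with harmonic map flow.
\emph{Ann. Sci. \'Ec. Norm. Sup\'er. (4)}, 45:101--142, 2012.

\bibitem{OAI}
OpenAI.
Positive scalar curvature forces rational inessentiality.
Preprint, github.com/openai/math, 2026.

\bibitem{Pe}
G.~Perelman.
The entropy formula for the Ricci flow and its geometric applications.
arXiv:math/0211159, 2002.

\bibitem{SY79}
R.~Schoen and S.-T. Yau.
On the structure of manifolds with positive scalar curvature.
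\emph{Manuscripta Math.}, 28:159--183, 1979.

\bibitem{SY81}
R.~Schoen and S.-T. Yau.
Proof of the positive mass theorem. II.
\emph{Comm. Math. Phys.}, 79:231--260, 1981.

\bibitem{SD}
Y.~Sun and X.~Dai.
Gromov rigidity of bi-invariant metrics on Lie groups and homogeneous spaces.
\emph{SIGMA}, 16, 2020.

\bibitem{WWXZ}
G.~Wang, J.~Wang, Z.~Xie and B.~Zhu.
Scalar-mean rigidity theorem and Llarull's theorem for nonspin manifolds.
arXiv:2609.15907, 2026.

\end{thebibliography}

\end{document}
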